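\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pr}{\operatorname{pr}}

\title{Orbit growth in arbitrary polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count billiard trajectories in a Euclidean polygon $P$, with no
assumption on its angles. The number of trajectories of length at most
$T$ between two points, divided by $T^2$, converges in $L^1(P\times P)$
to $\pi/\operatorname{area}(P)$. \par
The number of trajectories of length at most $T$ between vertices lies
between $cT^2/\log^2T$ and $\exp(C\log^2T)$.
\end{abstract}
\maketitle

\section{Introduction}

\begin{theorem}\label{thm:main}
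Let $P$ be a Euclidean polygon. Let $n_T(x,y)$ be the number of billiard
trajectories of length at most $T$ from $x$ to $y$, and let $N(T)$ be
the number of those that run from a vertex to a vertex. Then:
\begin{enumerate}
\item[(a)] $n_T/T^2\to\pi/\operatorname{area}(P)$ in $L^1(P\times P)$
as $T\to\infty$;
\item[(b)] $N(T)\ge cT^2/\log^2T$ for some $c>0$ and all large $T$, and
$\limsup_{T\to\infty}N(T)/T^2>0$;
\item[(c)] $N(T)\le\exp(C\log^2T)$ for some $C$ and all $T\ge2$.
\end{enumerate}
\end{theorem}

Part (a) determines the order and the constant of orbit growth between
typical points of every polygon. Parts (b) and (c) answer Katok's
request for explicit estimates of $N(T)$ from below and above
\cite{Katok04}. In particular, the growth exponent of $N$ is never less
than two, the value it takes for rational polygons.

The polygon may be nonconvex and may have holes. Trajectories are
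oriented, and they stop when they reach a vertex. Those counted by
$N(T)$ are called \emph{generalized diagonals}. A family of parallel
periodic orbits is bordered by generalized diagonals, so a bound of the
form (c) also holds for the number of such families. Part (a) implies
that almost every pair of points is joined by infinitely many
trajectories.

For a rectangle, these are lattice point problems. When all angles are
rational multiples of $\pi$, Masur proved that $N(T)$ is comparable to
$T^2$ \cite{Masur88,Masur90}. Exact asymptotics are due to Veech for
lattice surfaces \cite{Veech89} and to Eskin and Masur for typical
translation surfaces \cite{EM01}. Eskin, Mirzakhani and Mohammadi
obtained asymptotics, averaged in $\log T$, for every translation
surface \cite{EMM15}. These works rely on an action of
$\mathrm{SL}(2,\mathbb R)$ that is not available for irrational
polygons.

For a general polygon, Katok proved that $N(T)$ grows subexponentially
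\cite{Katok87}. His proof gives no rate. He later placed orbit growth
among five resistant problems in dynamics and conjectured that
$N(T)=O(T^{2+\varepsilon})$ \cite{Katok04}. The best explicit upper
bound known to us is Scheglov's $O(\exp T^\varepsilon)$, valid for
almost every triangle \cite{Scheglov13,Scheglov20}. The general lower
bound known to us is of linear order. It corresponds to Troubetzkoy's
quadratic bound for the symbolic complexity \cite{Troubetzkoy98,CHT02}.
Hooper found superlinear growth of periodic orbits in some irrational
polygons \cite{Hooper07}. Kr\"uger, Nogueira and Troubetzkoy obtained
quadratic growth of $N$ along subsequences for typical polygons
\cite{KNT}.

The closest predecessor of (a) is the work of Gutkin and Rams
\cite{GR09}. They used the quadratic growth of the mean of $n_T$ to
prove $n_T(x,y)=O(T^{2+\varepsilon})$ for almost every pair. The mean
gives no lower bound for a typical pair, because it could be carried
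by a small set. Part (a) shows that this does not happen.

Our method comes from the proof by F.~Rodriguez Hertz, J.~Rodriguez
Hertz and Wu that geodesic flows of nonpositively curved surfaces of
higher genus are ergodic \cite{RRW26}. They regularize an invariant
function supported where the curvature vanishes. The
Guillemin--Kazhdan identity \cite{GK80} then compares the gradient of
its fiber average with gradients of higher and higher angular Fourier
modes. The errors caused by regularization are added along this chain,
and Parseval's identity disposes of the far end. Lefeuvre used the same
Fourier framework for the singular set \cite{Lefeuvre26}. On flat cone
surfaces it was used by Forni and Moll \cite{FM25}, and by OpenAI to
prove ergodicity of irrational triangular billiards \cite{OpenAI26}.

We turn the chain into an estimate for operators and use that estimate
to count orbits. On the double of a polygon, all curvature sits at the
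vertices. In place of heat, we regularize by averaging over long thin
rectangles that avoid them. The chain shows that this average, followed
by the average over directions, gains a full derivative. The gain
resembles velocity averaging \cite{GLPS88}, but its constant depends
only on the area of the rectangles and not on their length. Using it at
both ends of a trajectory gives (a). Using it on the constant function
gives the first assertion of (b).

One intermediate statement, Proposition~\ref{prop:invariant}, is of
ergodic type. For rational polygons it follows from \cite{KMS86}, and
for irrational triangles from \cite{OpenAI26}. We prove the form we
need, using the circle of ideas of \cite{OpenAI26,RRW26}. The passage
from return times to saddle connections is of a kind familiar for
translation surfaces \cite{Bosh85,Vorobets97}.

Part (c) uses no Fourier analysis. It adapts Gusfield's halving
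argument for parametric shortest paths \cite{Gusfield80}. The input is
that a trajectory can turn through only polynomially many different
angles, a fact also behind the bounds for directional complexity in
\cite{GT96}.

We do not prove Katok's conjectured bound $O(T^{2+\varepsilon})$. We
also leave open whether the logarithm in (b) can be removed for all
$T$, and whether (a) holds almost everywhere.

\section{Outline of the proof}\label{sec:outline}

\subsection{Goal and strategy}

A \emph{flat surface} will be a closed connected oriented surface $S$
obtained by gluing finitely many Euclidean triangles isometrically
along their sides. Its vertices form the set $\Sigma$ of cone points,
whose angles are arbitrary. Geodesics are taken in
$S^\circ=S\setminus\Sigma$. A \emph{saddle connection} is an oriented
geodesic segment with both ends in $\Sigma$. From now on $n_T(x,y)$
counts geodesic segments from $x$ to $y$, and $N(T)$ counts saddle
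connections, in both cases of length at most $T$.

\begin{theorem}\label{thm:surface}
On a flat surface of area one, $n_T/(\pi T^2)\to1$ in $L^1(S\times S)$,
and $N(T)$ satisfies \textup{(b)} and \textup{(c)} of
Theorem~\ref{thm:main}.
\end{theorem}

Theorem~\ref{thm:main} follows by doubling the polygon; see
Section~\ref{subsec:polygon}. We fix $S$ of area one. Constants implied
by $\lesssim$ depend only on $S$ and on fixed bump functions.

\subsection{The Fourier chain as an inequality}

Let $X$ differentiate along the geodesic and $H$ across it, and let
$u_k$ be the $k$th angular Fourier mode of a function $u$ on the unit
tangent bundle. If $u$ vanishes near the cone points, the
Guillemin--Kazhdan identity has no curvature term. The gradient energy
then changes from degree $k-1$ to degree $k+1$ only through the failure
of invariance, which is the $k$th mode of $Xu$. Adding these changes
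gives
\[
 \|\nabla u_0\|^2\le4\|Xu\|\,\|Hu\|.
\]
This is proved in Section~\ref{sec:chain}.

\subsection{Regularization in free rectangles}

We average over rectangles of length of order $T$ and width of order
$w$, aligned with the geodesic, and keep only those that avoid
$\Sigma$. For the resulting operator $A$, the derivative $X$ costs
$1/T$ and $H$ costs $1/w$. Hence
\[
 \|\nabla(Af)_0\|^2\lesssim\frac{\|f\|^2}{Tw}.
\]
The discarded vectors have measure $\lesssim Tw$. A rectangle of this
shape resolves Fourier degrees up to $j=T/w$, so $w^2=Tw/j$. Fixing its
area is therefore the counterpart of taking the heat time inversely
proportional to the degree in \cite{RRW26}.
Section~\ref{sec:regularization} constructs $A$.

\subsection{Large area and the lower bound}

Take $f=1$. Then $(Af)_0$ vanishes within distance $w$ of the cone
points, and its gradient is small if $Tw$ is large. The logarithmic
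Poincar\'e inequality shows that few rectangles of area much larger
than $\log(1/w)$ avoid $\Sigma$. Most orbits therefore pass close to
cone points often. Two consecutive close passages determine a saddle
connection, and each saddle connection accounts for measure at most
$2w^2$. This gives the lower bound in Section~\ref{sec:saddle}, where
we also prove the upper bound.

\subsection{Small area and the two-point count}

When $Tw$ is small, little is discarded. The function $n_T/(\pi T^2)$
is then close in $L^1$ to the kernel of an operator on $L^2(S)$ that
gains one derivative on each side. In dimension two, such kernels form
a precompact subset of $L^2(S\times S)$. It remains to identify the weak
limit, which is constant because invariant functions have constant
fiber averages. This is carried out in Section~\ref{sec:completion}.

\section{Fourier modes and the chain inequality}\label{sec:chain}

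\subsection{The surface and its flows}

Let $M$ be the unit tangent bundle of $S^\circ$, with projection $\pr$
and Liouville probability measure $dm=dx\,d\theta/2\pi$. Functions on
$S$ are regarded as functions on $M$. Unmarked norms and inner products
are those of $L^2(m)$. In a Euclidean chart, put
\[
 X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad
 H=-\sin\theta\,\partial_1+\cos\theta\,\partial_2.
\]
These commuting vector fields are globally defined on $M$. Their flows
$g^t$ and $h^s$ are defined for all times off a null set, and preserve
$m$. They are conjugate by a quarter turn in the fibers.

Fix $w_0\le1/2$ so small that the discs $B(p,4w_0)$, $p\in\Sigma$, are
disjoint round cones that meet the edges of the triangulation only in
radii. Rescaling the angle at each cone point shows that $S$ is
bi-Lipschitz equivalent to a smooth closed surface. Thus $H^1(S)$
satisfies the Poincar\'e inequality. By the min--max principle, the form
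$\|\varphi\|^2+\|\nabla\varphi\|^2$ has a real orthonormal eigenbasis
$(e_n)_{n\ge1}$ of $L^2(S)$, with eigenvalues
\begin{equation}\label{eq:weyl}
 \lambda_n\gtrsim n.
\end{equation}

\subsection{The energy identity}

Write $u=\sum_ku_k$, where $u_k$ is locally a function of the base
point times $e^{ik\theta}$. The mode $u_0$ is the fiber average. Put
\[
 Y=-iH,\qquad \eta_\pm=\tfrac12(X\pm Y)
 =\tfrac12e^{\pm i\theta}(\partial_1\mp i\partial_2).
\]
The operators $\eta_\pm$ shift the degree by $\pm1$ and commute. Their
formal adjoints are $\eta_\pm^*=-\eta_\mp$.

Let $\mathcal W$ be the space of $u\in L^2(M)$ that vanish over a
neighborhood of $\Sigma$ and have distributional derivatives
$Xu,Hu\in L^2$. For such $u$ we have
$\eta_\pm u_k=(\eta_\pm u)_{k\pm1}\in L^2$. Each $u_k$ is therefore a
compactly supported $H^1$ function on $M$. It can be approximated in
$H^1$ by smooth compactly supported functions of degree $k$, which
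justifies integration by parts on each mode. We write
\[
 \langle\nabla u,\nabla u'\rangle
 =\langle Xu,Xu'\rangle+\langle Hu,Hu'\rangle.
\]
In degree zero this is the Dirichlet form of $S$.

\begin{lemma}\label{lem:GK}
For $u,u'\in\mathcal W$ and $k\in\mathbb Z$,
\[
 \langle\eta_+u_k,\eta_+u'_k\rangle
 =\langle\eta_-u_k,\eta_-u'_k\rangle
 =\tfrac14\langle\nabla u_k,\nabla u'_k\rangle.
\]
\end{lemma}

\begin{proof}
For smooth compactly supported modes, the first two quantities both
equal $-\langle\eta_+\eta_-u_k,u'_k\rangle$. By the parallelogram
identity, their sum is $\frac12\langle\nabla u_k,\nabla u'_k\rangle$.
The general case follows by approximation.
\end{proof}

\subsection{Adding the errors along the chain}

\begin{proposition}\label{prop:chain}
For $u,u'\in\mathcal W$ and $j\in\mathbb Z$,
\begin{equation}\label{eq:chain}
 \tfrac12\langle\nabla u_j,\nabla u'_j\rangle
 =\sum_{k=j+1,\,j+3,\,\dots}
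 \bigl(\langle(Xu)_k,(Yu')_k\rangle+\langle(Yu)_k,(Xu')_k\rangle\bigr).
\end{equation}
In particular,
\begin{equation}\label{eq:gradient}
 \|\nabla u_j\|^2\le4\|Xu\|\,\|Hu\|.
\end{equation}
\end{proposition}

\begin{proof}
We have
\begin{equation}\label{eq:modes}
 (Xu)_k=\eta_+u_{k-1}+\eta_-u_{k+1},\qquad
 (Yu)_k=\eta_+u_{k-1}-\eta_-u_{k+1}.
\end{equation}
Let $E_k=\langle\eta_+u_k,\eta_+u'_k\rangle$. When the $k$th summand of
\eqref{eq:chain} is expanded, the mixed terms cancel. What remains is
\[
 2\langle\eta_+u_{k-1},\eta_+u'_{k-1}\rangle
 -2\langle\eta_-u_{k+1},\eta_-u'_{k+1}\rangle
 =2E_{k-1}-2E_{k+1},
\]
by Lemma~\ref{lem:GK}. Parseval's identity gives
$\sum_k|E_k|\le\|\eta_+u\|\,\|\eta_+u'\|$, so $E_k\to0$ and the series
telescopes to $2E_j$. This is \eqref{eq:chain}. Taking $u'=u$ and
applying Cauchy--Schwarz gives \eqref{eq:gradient}.
\end{proof}

\section{Regularization away from the cone points}\label{sec:regularization}

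\subsection{Free rectangles}

For $z=(t,s)$ let $\Phi_z=h^s\circ g^t$. This map preserves $m$. Put
$R(T,w)=[-T,T]\times[-w,w]$, and let $F(T,w)$ be the set of $v\in M$
for which $\Phi_zv$ is defined for every $z\in R(T,w)$.

For $v\in F(T,w)$, the map $z\mapsto\pr\Phi_zv$ is the normal
exponential map of a geodesic in a flat surface. It is thus a local
isometry from $R(T,w)$ into $S^\circ$, and it sends the first
coordinate vector at $z$ to $\Phi_zv$. We call it the \emph{free
rectangle} of $v$. Inside it, $g^t$ and $h^s$ act as commuting
translations. If $T\ge w$, it contains every geodesic of length $w$
from $\pr v$, so $\pr v$ is at distance more than $w$ from $\Sigma$.

For $w\le w_0$, let $\Gamma_w$ consist of the vectors based within
distance $w$ of a cone point and perpendicular to the radius. A
perpendicular of length at most $w$ from an orbit meets $\Sigma$
exactly when the orbit crosses $\Gamma_w$. Up to a null set, $F(T,w)$
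is therefore the set of vectors whose orbits miss $\Gamma_w$ during
$[-T,T]$.

The section $\Gamma_w$ has two sheets over each punctured disc. In
polar coordinates $(r,\vartheta)$ on the cone, put
$d\nu=dr\,d\vartheta/2\pi$ on each sheet. Then $dm=d\nu\,dt$ in flow
coordinates. If $\beta$ is the sum of the cone angles, we obtain
\begin{equation}\label{eq:flux}
 \nu(\Gamma_w)=\frac{\beta w}{\pi},\qquad
 m\bigl(M\setminus F(T,w)\bigr)\le2T\nu(\Gamma_w)\lesssim Tw.
\end{equation}

\subsection{The averaging operator}

Let $T\ge1$ and $w\le w_0/2$, and write $F=F(2T,2w)$. For a real smooth
function $a$ supported in the interior of $R(T,w)$, define
\[
 A_af=\int a(z)\,(\mathbf1_Ff)\circ\Phi_z\,dz.
\]
For $z\in R(T,w)$ we have $\Phi_z^{-1}=\Phi_{-z}$ on $F$. Hence
\begin{equation}\label{eq:adjoint}
 A_a^*\psi=\mathbf1_F\int a(z)\,\psi\circ\Phi_{-z}\,dz.
\end{equation}

\begin{lemma}\label{lem:average}
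For $f\in L^2(M)$, the function $A_af$ belongs to $\mathcal W$ and
vanishes over the $w$-neighborhood of $\Sigma$. Moreover,
\[
 \|A_af\|\le\|a\|_1\|\mathbf1_Ff\|,\qquad
 XA_af=-A_{\partial_ta}f,\qquad HA_af=-A_{\partial_sa}f,
\]
and
\begin{equation}\label{eq:gain}
 \|\nabla(A_af)_0\|^2
 \le4\|\partial_ta\|_1\|\partial_sa\|_1\|\mathbf1_Ff\|^2.
\end{equation}
\end{lemma}

\begin{proof}
The norm bound is Minkowski's inequality. If $\Phi_zv\in F$ with
$z\in R(T,w)$, then $v\in F(T,w)$, which gives the statement about the
support. For $\psi\in C_c^\infty(M)$ and $v\in F$, the function
$z\mapsto\psi(\Phi_{-z}v)$ is smooth on $R(T,w)$. Its partial
derivatives are $-(X\psi)(\Phi_{-z}v)$ and $-(H\psi)(\Phi_{-z}v)$.
Integration by parts in \eqref{eq:adjoint} gives
$A_a^*X\psi=A_{\partial_ta}^*\psi$ and
$A_a^*H\psi=A_{\partial_sa}^*\psi$. These are the asserted identities
in distributions. Now \eqref{eq:gain} follows from \eqref{eq:gradient}.
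\end{proof}

Fix a smooth probability density $a^0$ supported in $(-1,1)^2$. The
\emph{standard weight} is $a(t,s)=(Tw)^{-1}a^0(t/T,s/w)$. It satisfies
$\|\partial_t^i\partial_s^ja\|_1\lesssim T^{-i}w^{-j}$ for $i+j\le2$.

\subsection{The fiber average of an invariant function}

\begin{proposition}\label{prop:invariant}
If $f\in L^\infty(M)$ is invariant under the geodesic flow, then $f_0$
is constant almost everywhere.
\end{proposition}

\begin{proof}
Assume $|f|\le1$. Call a pair $(\varepsilon,w)$ \emph{admissible} if
$w\le\varepsilon\le1$, $w\le w_0/2$, and
$\|f\circ h^s-f\|\le\sqrt\varepsilon$ for all $|s|\le w$. The flow $h^s$
is strongly continuous on $L^2$, so for each $\varepsilon$ all small
$w$ are admissible. Put $T=\varepsilon/w$ and $u=A_af$, with the
standard weight.

By invariance, $f\circ\Phi_z-f=(f\circ h^s-f)\circ g^t$. Together with
\eqref{eq:flux}, this gives
$\|(\mathbf1_Ff)\circ\Phi_z-f\|\lesssim\sqrt\varepsilon$ for
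$z\in R(T,w)$. Thus, for any weight $b$,
\[
 \Bigl\|A_bf-\Bigl(\int b\Bigr)f\Bigr\|\lesssim\sqrt\varepsilon\,\|b\|_1.
\]
We apply this to $a$, and to its derivatives, which have integral zero:
\begin{equation}\label{eq:four}
 \|u-f\|\lesssim\sqrt\varepsilon,\quad
 \|Xu\|\lesssim\frac w{\sqrt\varepsilon},\quad
 \|Hu\|\lesssim\frac{\sqrt\varepsilon}w,\quad
 \|XXu\|+\|HXu\|\lesssim\frac1{\sqrt\varepsilon}.
\end{equation}
By \eqref{eq:gradient}, $\|\nabla u_k\|\lesssim1$ for every $k$ and
every admissible pair. Consequently $f_0\in H^1(S)$. As
$\varepsilon\to0$ through admissible pairs, $u\to f$ and $Xu\to0$ in
$L^2$, and $u_0\to f_0$ weakly in $H^1(S)$.

Let $u'$ come from a second admissible pair $(\varepsilon',w')$. We
estimate the right side of \eqref{eq:chain} with $j=0$. The terms
$\langle(Yu)_k,(Xu')_k\rangle$ contribute at most $\|Hu\|\,\|Xu'\|$.

For the other terms, put $q=Xu$. This function lies in $\mathcal W$ by
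Lemma~\ref{lem:average}. Fix an integer $J\ge1$. By \eqref{eq:modes}
we have $\|(Yu')_k\|\lesssim1$, so the degrees $0<k<J$ contribute
$\lesssim\sqrt J\,\|q\|$. For $k\ge J$, integrate by parts:
\[
 \langle q_k,(Yu')_k\rangle
 =-\langle\eta_-q_k,u'_{k-1}\rangle+\langle\eta_+q_k,u'_{k+1}\rangle.
\]
These degrees contribute at most
$(\|\eta_-q\|+\|\eta_+q\|)(\sum_{k\ge J-1}\|u'_k\|^2)^{1/2}$.
Letting $\varepsilon'\to0$ and using \eqref{eq:four}, we obtain
\[
 |\langle\nabla u_0,\nabla f_0\rangle|
 \lesssim\frac1{\sqrt\varepsilon}
 \biggl(w\sqrt J+\Bigl(\sum_{k\ge J-1}\|f_k\|^2\Bigr)^{1/2}\biggr).
\]

Take $J=\lceil1/w\rceil$. For fixed $\varepsilon$, Parseval's identity
shows that the right side tends to zero with $w$. We can therefore
choose admissible pairs with $\varepsilon\to0$ along which
$\langle\nabla u_0,\nabla f_0\rangle\to0$. By weak convergence the
limit is also $\|\nabla f_0\|^2$. Hence $f_0$ is constant.
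\end{proof}

\section{Counting saddle connections}\label{sec:saddle}

\subsection{Free rectangles of large area are rare}

\begin{proposition}\label{prop:rare}
For $T\ge2$ and $w\le w_0$,
\[
 m\bigl(F(T,w)\bigr)\lesssim\frac{\log(1/w)}{Tw}.
\]
\end{proposition}

\begin{proof}
Let $\mu=m(F(T,w))$. Apply Lemma~\ref{lem:average} to $f=1$, with
parameters $T/2,w/2$ and the standard weight. The function
$\varphi=(A_a1)_0$ vanishes on $B(p,w/2)$ for $p\in\Sigma$, and
\[
 \int_S\varphi\,dx=\mu,\qquad \|\nabla\varphi\|^2\lesssim\frac\mu{Tw}.
\]
Let $\bar\varphi(r)$ be its mean on the circle of radius $r$ about one
such $p$. For $2w_0\le r<4w_0$, Cauchy--Schwarz gives
\[
 |\bar\varphi(r)|^2
 \le\int_{w/2}^r\frac{d\rho}\rho\,
    \int_{w/2}^r|\bar\varphi'(\rho)|^2\rho\,d\rho
 \lesssim\log(1/w)\,\|\nabla\varphi\|^2.
\]
By the Poincar\'e inequality, the mean of $\varphi$ over this fixed
annulus differs from $\mu$ by $\lesssim\|\nabla\varphi\|$. Therefore
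$\mu^2\lesssim\log(1/w)\,\mu/(Tw)$.
\end{proof}

\subsection{From close passages to saddle connections}

For $v\in\Gamma_w$, let $\tau(v)$ be the first return time to
$\Gamma_w$. We ignore the $\nu$-null set of orbits that hit $\Sigma$.

\begin{lemma}\label{lem:passage}
Each $v\in\Gamma_w$ with $\tau(v)<\infty$ determines a saddle
connection $\gamma(v)$ with $\tau(v)\le|\gamma(v)|\le\tau(v)+2w$. For
every saddle connection $\gamma$,
\[
 \nu\{v:\gamma(v)=\gamma\}\le\frac{2w^2}{|\gamma|}.
\]
\end{lemma}

\begin{proof}
The orbit misses $\Gamma_w$ for $0<t<\tau$. Hence
$z\mapsto\pr\Phi_zv$ is a local isometry from $(0,\tau)\times[-w,w]$
into $S^\circ$. Its continuous extension to the closed rectangle sends
two points $(0,s_0)$ and $(\tau,s_1)$ to cone points. The segment
between them maps to a saddle connection $\gamma(v)$, whose length is
as stated.

Let $\alpha\in(-\pi/2,\pi/2)$ be the angle between this segment and the
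$t$-axis. Then $|\sin\alpha|\le2w/|\gamma|$, so
$|\alpha|\le\pi w/|\gamma|$. At the initial cone point, the radius
leading to $\pr v$ makes an angle $\pm\pi/2-\alpha$ with $\gamma$. The
sign is determined by the sheet of $\Gamma_w$. On each of the two
sheets, $\vartheta$ is thus confined to an interval of length
$2\pi w/|\gamma|$, while $r\le w$. The bound follows.
\end{proof}

We can now prove (b). Take $w=L\log T/T$, where $L$ is a large constant
and $T$ is large. Proposition~\ref{prop:rare} gives
$m(F(T,w))\le1/4$. Almost every orbit starting outside
$g^TF(T,w)\cup g^{-T}F(T,w)$ crosses $\Gamma_w$ both during $[-2T,0]$
and during $[0,2T]$. Its starting vector then lies between two
consecutive crossings at most $4T$ apart. By Lemma~\ref{lem:passage},
\[
 \frac12\le\int_{\{\tau\le4T\}}\tau\,d\nu
 \le\sum_{|\gamma|\le5T}|\gamma|\,\frac{2w^2}{|\gamma|}
 =2w^2N(5T).
\]
This proves $N(T)\gtrsim T^2/\log^2T$ for all large $T$.

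For the second assertion, take $w=2\pi/(\beta T)$, so that
$\nu(\Gamma_w)=2/T$. The orbit segments between consecutive crossings
are disjoint, whence $T\nu\{\tau>T\}\le1$. For large $T$ it follows
that
\[
 \frac1T\le\nu\{\tau\le T\}\le2w^2\sum_{|\gamma|\le2T}\frac1{|\gamma|}.
\]
The last sum is therefore $\gtrsim T$. If $N(T)$ were $o(T^2)$,
summation over dyadic ranges of lengths would make it $o(T)$. Hence
$\limsup N(T)/T^2>0$.

\subsection{The upper bound}

Let $Q(n)$ be the number of saddle connections that cross at most $n$
edges of the triangulation, and let $d$ be the number of edges.

\begin{proposition}\label{prop:halving}
For $n\ge1$,
\[
 Q(2n)+1\lesssim n^{d+1}\bigl(Q(n)+1\bigr).
\]
\end{proposition}

\begin{proof}
Place each triangle in the plane, preserving orientation. A direction
inside a triangle is then an element of $\mathbb R/2\pi\mathbb Z$.
Crossing an edge $e$ adds $\pm\omega_e$ to the direction, where
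$\omega_e$ is the rotation angle of the gluing.

A saddle connection that is not an edge starts inside a corner $c$ of
some triangle and ends inside a corner $c'$. Its \emph{word} lists the
sides through which it successively leaves triangles. The word and the
two corners determine the saddle connection: after unfolding the
triangles along the word, it is the segment joining the two vertices.
In particular, $Q(n)$ is finite.

For a direction $\theta$ inside a corner $c$, let $W_c(\theta)$ consist
of the first $n$ letters of the ray in that direction. It is defined
unless the ray reaches a vertex after fewer than $n$ crossings, which
excludes at most $Q(n)$ directions. It is locally constant where
defined. The domain of $W_c$ is thus a union of at most $Q(n)+1$
disjoint open arcs, on each of which $W_c$ is constant.

Now let $\gamma$ cross $\ell$ edges, with $n<\ell\le2n$, and start in
the corner $c$ with direction $\theta$. The reverse of $\gamma$ starts
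in a corner $c'$ with direction $\theta+\pi+\omega$. Here
$\omega=\sum_ek_e\omega_e$ with integers $|k_e|\le2n$, so $\omega$ takes
at most $(4n+1)^d$ values. Since $\ell\le2n$, the word of $\gamma$ is
determined by $\ell$ and the pair
\[
 \bigl(W_c(\theta),\,W_{c'}(\theta+\pi+\omega)\bigr).
\]
Fix $c$, $c'$ and $\omega$, and regard this pair as a function of the
single variable $\theta$. It is constant on each component of the
intersection of two unions of disjoint arcs. Each component starts at
the initial endpoint of one of those arcs, so there are at most
$2(Q(n)+1)$ components. Summing over $c$, $c'$, $\omega$ and $\ell$
proves the proposition.
\end{proof}

Iteration gives $\log(Q(2^j)+1)\lesssim j^2$ for $j\ge1$. To pass to
geometric length, cut a geodesic into pieces of a small fixed length.
A piece that meets some $B(p,w_0)$ lies in $B(p,2w_0)$. Seen from $p$,
it sweeps an angle less than $\pi$, so it crosses boundedly many edges.
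Any other piece crosses at most one edge, if the fixed length is small
enough. Hence $N(T)\le Q(\lceil CT\rceil)$ for $T\ge2$, and (c) follows.

\section{Completion of the proof}\label{sec:completion}

\subsection{The weak limit of the two-point count}

Choose $v$ with law $m$ and, independently, $r\in[0,T]$ with density
$2r/T^2$. Let $\Lambda_T$ be the law of $(\pr v,\pr g^rv)$. The
exponential map at $x\in S^\circ$ is a local isometry, defined off
countably many half-lines. Changing variables in polar coordinates
therefore gives
\begin{equation}\label{eq:density}
 d\Lambda_T=\frac{n_T(x,y)}{\pi T^2}\,dx\,dy.
\end{equation}

Let $\varphi,\psi$ be bounded real functions on $S$. By the spectral
theorem, $\int_0^T2rT^{-2}\psi\circ g^r\,dr$ converges in $L^2(M)$ to
the projection $\psi^*$ of $\psi$ onto the invariant functions. This
projection is bounded and has the same integral as $\psi$.
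Proposition~\ref{prop:invariant} gives $\psi^*_0=\int\psi$. Since
$\varphi$ depends only on the base point,
\begin{equation}\label{eq:weak}
 \int\varphi(x)\psi(y)\,d\Lambda_T\longrightarrow
 \langle\varphi,\psi^*\rangle=\int\varphi\,dx\int\psi\,dy.
\end{equation}

\subsection{Approximation by free rectangles}

Fix $\delta\in(0,1)$. Choose smooth probability densities
$\alpha_1,\alpha_2$ supported in $(-2,2)$ such that the difference of
independent variables with these densities has a density within
$\delta$ of $2r\mathbf1_{[0,1]}$ in $L^1$. Fix a smooth probability
density $\rho$ supported in $(-1,1)$. For large $T$, put $w=\delta/T$
and
\[
 a_i(t,s)=\frac1{Tw}\,\alpha_i(t/T)\,\rho(s/w),\qquad i=1,2.
\]
Let $A_i=A_{a_i}$ be the operators of Lemma~\ref{lem:average} for the
rectangle $R(2T,w)$. Thus $F=F(4T,2w)$, and
$m(M\setminus F)\lesssim\delta$ by \eqref{eq:flux}.

Let $\Lambda'_T$ be the image of the measure
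$\mathbf1_F(v)\,dm(v)\,a_1(z_1)\,dz_1\,a_2(z_2)\,dz_2$ under
\[
 (v,z_1,z_2)\longmapsto(\pr\Phi_{-z_1}v,\ \pr\Phi_{-z_2}v).
\]
By \eqref{eq:adjoint}, for bounded real $\varphi,\psi$ on $S$,
\begin{equation}\label{eq:kernel}
 \int\varphi(x)\psi(y)\,d\Lambda'_T=\langle A_1^*\varphi,A_2^*\psi\rangle.
\end{equation}

\begin{lemma}\label{lem:approx}
In total variation,
$\limsup_{T\to\infty}\|\Lambda_T-\Lambda'_T\|_{\mathrm{TV}}\lesssim\delta$.
\end{lemma}

\begin{proof}
Fix $z_1,z_2$ and put $z=z_1-z_2$. For $v\in F$, the segment from
$-z_1$ to $-z_2$ lies in the free rectangle of $v$. Its image is a
geodesic of length $|z|$. The initial vector $v'$ of that geodesic is
$\Phi_{-z_1}v$ rotated through the argument of $z$. The map
$v\mapsto v'$ preserves $m$, so it carries $\mathbf1_Fm$ to a measure
that is at most $m$ and has mass $m(F)$.

Consequently $\Lambda'_T$ is within $m(M\setminus F)$ of the law of
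$(\pr v',\pr g^{|z|}v')$, where $v'$ has law $m$ and is independent of
$z$. It remains to compare the law of $|z|/T$ with the density
$2r\mathbf1_{[0,1]}$.

Write $z/T=(t,\sigma)$. The variables $t$ and $\sigma$ are independent,
and $|\sigma|\le2/T^2$. The density $\kappa$ of $|t|$ is continuous on
$(0,\infty)$, does not depend on $T$, and is within $\delta$ of
$2r\mathbf1_{[0,1]}$. Given $\sigma$, the density of $|z|/T$ at
$r>|\sigma|$ is
\[
 \kappa\bigl(\sqrt{r^2-\sigma^2}\bigr)\,\frac r{\sqrt{r^2-\sigma^2}}.
\]
As $\sigma\to0$ this tends to $\kappa$ pointwise, and hence in $L^1$ by
Scheff\'e's lemma.
\end{proof}

\subsection{Compactness of the kernels}

\begin{lemma}\label{lem:compact}
For fixed $\delta$ and all large $T$, the measures $\Lambda'_T$ have
densities in a fixed compact subset of $L^2(S\times S)$.
\end{lemma}

\begin{proof}
We write $C_\delta$ for constants independent of $T$. Since
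$Tw=\delta$, estimate \eqref{eq:gain} shows that $f\mapsto(A_if)_0$
maps $L^2(M)$ to $H^1(S)$ with norm at most $C_\delta$. By duality,
\[
 \Bigl\|A_i^*\sum_n\xi_n\sqrt{\lambda_n}\,e_n\Bigr\|
 \le C_\delta\|\xi\|_{\ell^2}
\]
for finitely supported sequences $\xi$. Put
\[
 k_{nl}=\langle A_1^*e_n,A_2^*e_l\rangle,\qquad
 c_{nl}=\sqrt{\lambda_n\lambda_l}\,k_{nl}.
\]
Then $(c_{nl})$ is the matrix of an operator on $\ell^2$ of norm at
most $C_\delta$. Each of its rows and columns has $\ell^2$ norm at most
$C_\delta$. It follows that
\begin{align*}
 \sum_{n,l}(\lambda_n\lambda_l)^{1/4}|k_{nl}|^2
 &=\sum_{n,l}(\lambda_n\lambda_l)^{-3/4}|c_{nl}|^2\\
 &\le\frac12\sum_{n,l}\bigl(\lambda_n^{-3/2}+\lambda_l^{-3/2}\bigr)|c_{nl}|^2
 \le C_\delta\sum_n\lambda_n^{-3/2}.
\end{align*}
The last series converges by \eqref{eq:weyl}. The weights
$(\lambda_n\lambda_l)^{1/4}$ tend to infinity, so the functions
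$k_T=\sum_{n,l}k_{nl}\,e_n\otimes e_l$ lie in a fixed compact subset of
$L^2(S\times S)$. By \eqref{eq:kernel}, the measures $\Lambda'_T$ and
$k_T\,dx\,dy$ agree on products of bounded functions. They are
therefore equal.
\end{proof}

Let $T_j\to\infty$. By \eqref{eq:density} and
Lemmas~\ref{lem:approx} and~\ref{lem:compact}, for every $\delta$ the
functions $n_{T_j}/(\pi T_j^2)$ eventually lie within $C\delta$ of a
compact subset of $L^1(S\times S)$. The sequence is thus totally
bounded in $L^1$. By \eqref{eq:weak}, its only possible limit point is
the constant function $1$. Hence $n_T/(\pi T^2)\to1$ in $L^1$. Together
with Section~\ref{sec:saddle}, this proves Theorem~\ref{thm:surface}.

\subsection{Return to the polygon}\label{subsec:polygon}

The assertions of Theorem~\ref{thm:main} are unchanged by scaling, so
assume that $P$ has area $1/2$. Triangulate $P$ using only its
vertices, and glue it to its mirror image along the boundary. The
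result is a flat surface $S$ of area one. The folding map $S\to P$
sends geodesics to billiard trajectories.

Each generalized diagonal lifts to one or two saddle connections, and
every saddle connection arises in this way. This gives (b) and (c). For
interior points $x,y\in P$, a billiard trajectory from $x$ to $y$ has a
unique lift starting at $x$. The lift ends at $y$ or at its mirror
image $y^*$. Therefore
\[
 n_T^P(x,y)=n_T^S(x,y)+n_T^S(x,y^*).
\]
By Theorem~\ref{thm:surface}, $n_T^P/T^2$ converges in $L^1(P\times P)$
to $2\pi=\pi/\operatorname{area}(P)$. This proves (a). \qed

\begin{thebibliography}{99}

\bibitem{Bosh85} M.~Boshernitzan, \emph{A condition for minimal
interval exchange maps to be uniquely ergodic}, Duke Math. J.
\textbf{52} (1985), 723--752.

\bibitem{CHT02} J.~Cassaigne, P.~Hubert and S.~Troubetzkoy,
\emph{Complexity and growth for polygonal billiards}, Ann. Inst.
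Fourier \textbf{52} (2002), 835--847.

\bibitem{EM01} A.~Eskin and H.~Masur, \emph{Asymptotic formulas on flat
surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 443--478.

\bibitem{EMM15} A.~Eskin, M.~Mirzakhani and A.~Mohammadi,
\emph{Isolation, equidistribution, and orbit closures for the
$\mathrm{SL}(2,\mathbb R)$ action on moduli space}, Ann. of Math.
\textbf{182} (2015), 673--721.

\bibitem{FM25} G.~Forni and N.~Moll, \emph{Cohomological equation for
geodesic flows on flat surfaces}, preprint, 2025.

\bibitem{GLPS88} F.~Golse, P.-L.~Lions, B.~Perthame and R.~Sentis,
\emph{Regularity of the moments of the solution of a transport
equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.

\bibitem{GK80} V.~Guillemin and D.~Kazhdan, \emph{Some inverse spectral
results for negatively curved $2$-manifolds}, Topology \textbf{19}
(1980), 301--312.

\bibitem{Gusfield80} D.~Gusfield, \emph{Sensitivity analysis for
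combinatorial optimization}, Ph.D. thesis, University of California,
Berkeley, 1980.

\bibitem{GR09} E.~Gutkin and M.~Rams, \emph{Growth rates for geometric
complexities and counting functions in polygonal billiards}, Ergodic
Theory Dynam. Systems \textbf{29} (2009), 1163--1183.

\bibitem{GT96} E.~Gutkin and S.~Troubetzkoy, \emph{Directional flows
and strong recurrence for polygonal billiards}, Pitman Res. Notes Math.
Ser. \textbf{362}, Longman, 1996, 21--45.

\bibitem{Hooper07} W.~P.~Hooper, \emph{Lower bounds on growth rates of
periodic billiard trajectories in some irrational polygons}, J. Mod.
Dyn. \textbf{1} (2007), 649--663.

\bibitem{Katok87} A.~Katok, \emph{The growth rate for the number of
singular and periodic orbits for a polygonal billiard}, Comm. Math.
Phys. \textbf{111} (1987), 151--160.

\bibitem{Katok04} A.~Katok, \emph{Five most resistant problems in
dynamics}, MSRI--Evans lecture, Berkeley, 2004.

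\bibitem{KMS86} S.~Kerckhoff, H.~Masur and J.~Smillie,
\emph{Ergodicity of billiard flows and quadratic differentials}, Ann.
of Math. \textbf{124} (1986), 293--311.

\bibitem{KNT} T.~Kr\"uger, A.~Nogueira and S.~Troubetzkoy, preprint on
the complexity of billiards in typical polygons.

\bibitem{Lefeuvre26} T.~Lefeuvre, \emph{On the singular set of the
geodesic flow on nonpositively curved surfaces}, arXiv:2610.16612.

\bibitem{Masur88} H.~Masur, \emph{Lower bounds for the number of saddle
connections and closed trajectories of a quadratic differential},
Holomorphic Functions and Moduli I, Springer, 1988, 215--228.

\bibitem{Masur90} H.~Masur, \emph{The growth rate of trajectories of a
quadratic differential}, Ergodic Theory Dynam. Systems \textbf{10}
(1990), 151--176.

\bibitem{OpenAI26} OpenAI, \emph{Ergodicity of triangular billiards
with an irrational angle}, preprint, September 2026,
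\texttt{github.com/openai/math}.

\bibitem{RRW26} F.~Rodriguez Hertz, J.~Rodriguez Hertz and W.~Wu,
\emph{Ergodicity of the geodesic flow on nonpositively curved
surfaces}, arXiv:2610.27697.

\bibitem{Scheglov13} D.~Scheglov, \emph{Growth of periodic orbits and
generalized diagonals for typical triangular billiards}, J. Mod. Dyn.
\textbf{7} (2013), 31--44.

\bibitem{Scheglov20} D.~Scheglov, \emph{Complexity growth of a typical
triangular billiard is weakly exponential}, J. Anal. Math.
\textbf{142} (2020), 105--124.

\bibitem{Troubetzkoy98} S.~Troubetzkoy, \emph{Complexity lower bounds
for polygonal billiards}, Chaos \textbf{8} (1998), 242--244.

\bibitem{Veech89} W.~A.~Veech, \emph{Teichm\"uller curves in moduli
space, Eisenstein series and an application to triangular billiards},
Invent. Math. \textbf{97} (1989), 553--583.

\bibitem{Vorobets97} Ya.~B.~Vorobets, \emph{Ergodicity of billiards in
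polygons}, Sb. Math. \textbf{188} (1997), 389--434.

\end{thebibliography}
\end{document}
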